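# Binary Regression in Proportional Dimension with an Unknown Design via Random Splitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider inference on one coefficient of a binary regression model when the dimension $d$ is proportional to the sample size $n$, the coefficients are not sparse, and the law of the covariates is unknown and only sub-Gaussian. The available bias corrections in this regime rely on Gaussian or similarly structured covariates. We determine exactly which links allow root-$n$ inference without such structure. For a regular link, it is possible at some positive ratio $d/n$ if and only if the link is a ratio of two entire functions of growth at most $e^{C|t|^2}$. It is therefore possible for the logistic and probit links, and impossible for the complementary log-log and Cauchy links. Our estimator adapts the random splitting of Bao, Cheong, Li and Qiu (2026): we split the sample into $O(\log n)$ parts and multiply each part by a matrix whose square is zero. The estimator is computable in polynomial time and asymptotically normal. The same method gives root-$n$ inference on an average treatment effect in proportional dimension, with a logistic propensity score and no outcome model.

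## 1 Introduction

Logistic and probit regression are the basic models for a binary outcome with many covariates. We observe $n$ independent copies of $Z=(X,Y)\in\mathbb R^d\times\{0,1\}$, where

$$\mathbb P(Y=1\mid X)=g(X^\top\theta).\tag{1.1}$$

The link $g$ is known, and $\theta$ is unknown and need not be sparse. The goal is to estimate a contrast $u^\top\theta$ with error of order $n^{-1/2}$ and to give a confidence interval for it. We allow $d$ to be a fixed fraction of $n$, and we assume only that $X$ is sub-Gaussian and nondegenerate. Its coordinates may be discrete and dependent, and may include an intercept.

The classical theory of the maximum likelihood estimator requires roughly $d^2\ll n$ (Portnoy, 1988; He and Shao, 2000). For $d\asymp n$, Sur and Candès (2019) showed that the logistic estimator is biased and found the correction for independent Gaussian covariates. Extensions include Zhao, Sur and Candès (2022), Bellec (2022) and Chen, Liu and Mukherjee (2024). These works assume a Gaussian design, or enough independence for the Gaussian formulas to persist. For other designs, Zhao and Candès (2022) propose a resized bootstrap and support it by simulation.

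The difficulty is that each observation moves its own fitted value by an amount of order $d/n$. For a Gaussian design, rotational invariance reduces the resulting bias to a scalar factor. For a general design, both its size and its direction depend on the unknown law of $X$.

Several corrections avoid assumptions on the form of this law. Lin, Su, Mou, Ding and Wainwright (2024) show that the jackknife gives root-$n$ inference in generalized linear models for $d\ll n^{2/3}$. Higher-order corrections are developed by Robins et al. (2008), Zhou, Li and Zhang (2021), Koltchinskii and Li (2023) and Bonhomme et al. (2026). The closest work is Chang and Kuchibhotla (2026), who use U-statistics of logarithmic order and reach $d\log^2n=o(n)$ in linear regression. We know of no earlier root-$n$ procedure for (1.1) with $d\asymp n$ and a general design, and of no result deciding whether one exists.

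Our starting point is the random splitting of Bao, Cheong, Li and Qiu (2026), which builds on Bordenave, Coste and Nadakuditi (2023). They face a similar bias: an outlier of a spiked symmetric matrix is shifted by an amount that depends on an unknown variance profile. They divide the entries at random into two matrices $W_1,W_2$ and form

$$E\otimes W_1+E^\top\otimes W_2,\qquad E=\begin{pmatrix}0&1\\0&0\end{pmatrix}.\tag{1.2}$$

Since $E^2=0$, neither part is ever multiplied directly by itself. The unknown shift disappears, and a known dilution factor remains.

In a nonlinear estimating equation, an observation can also interact with itself through longer chains. We therefore use $q\asymp\log n$ parts and *commuting* square-zero matrices. We solve the asymmetrized equation and divide out the dilution. This works even though each part contains far fewer than $d$ observations.

Our first result is a dichotomy. Call $g$ admissible if it is a ratio of two entire functions of growth at most $e^{C|t|^2}$. For an admissible link, our estimator is root-$n$ consistent and asymptotically normal whenever $d\le\kappa n$, where $\kappa>0$ is a constant (Theorem 2.3). For any other regular link, no estimator is uniformly root-$n$ consistent at any positive ratio $d/n$ (Theorem 2.5). The condition arises because $X^\top\theta$ can be learned only up to a nearly Gaussian error of constant variance, and Gaussian averages are entire functions of this growth.

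Our second result concerns the average treatment effect under a logistic propensity score. With no outcome model, Su, Mou, Ding and Wainwright (2023) and Lin et al. (2024) obtain root-$n$ inference for $d\ll n^{2/3}$. For $d\asymp n$, Jiang, Mukherjee, Sen and Sur (2025) assume Gaussian covariates and linear outcomes. Theorem 3.1 covers $d\le\kappa n$ with neither assumption.

The analysis differs from that of Bao et al., which rests on a Dyson equation. Our estimator is a sum of U-statistics of the parts, as in the expansion of Zhou, Li and Zhang, and it is computed as in color coding (Alon, Yuster and Zwick, 1995). The main step uses the isometry of Bargmann (1961) to express its variance through a Gaussian analytic map. That map has norm of order $\sqrt d$, however large the contribution of one observation may be. Entire estimating functions are familiar from measurement error models (Stefanski, 1989; Huang and Wang, 2001). The lower bound combines a zero-information argument, in the spirit of Chamberlain (2010), with a cavity computation (Talagrand, 2011).

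We do not determine the largest possible $\kappa$ or the smallest asymptotic variance. The polynomial running time may have large degree.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_p$ for the $L^p$ norm, and $(q)_j=q(q-1)\cdots(q-j+1)$. The transpose $^\top$ involves no conjugation. Constants $c,C>0$ may vary between lines and do not depend on $n$ or $d$. The dimension, the law of $Z$ and the contrast may vary arbitrarily with $n$, so all limits are uniform over them.

Section 2 presents the estimator and the dichotomy, and Section 3 treats the average treatment effect. Section 4 states the auxiliary lemmas and proves the main results. The lemmas are proved in the appendix.

## 2 Binary Regression Model

### 2.1 Random-Splitting Estimator

**Assumption A.** Fix $K\ge1$.

- **(A1) (Regular link)** The link $g:\mathbb R\to(0,1)$ is $C^2$, with $g'>0$. Writing $g_1=g$ and $g_0=1-g$, the functions $g'^2/(g_0g_1)$, $(\log g_0)''$ and $(\log g_1)''$ are bounded above.
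- **(A2) (Design)** For every unit vector $u\in\mathbb R^d$, we have $\mathbb E\exp\{(u^\top X)^2/K^2\}\le2$ and $\mathbb E(u^\top X)^2\ge K^{-2}$.
- **(A3) (Signal)** Model (1.1) holds with $|\theta|\le K$.

Let $\mathcal P_d(g,K)$ be the set of laws satisfying (A2) and (A3). The logistic, probit, complementary log-log and Cauchy links all satisfy (A1).

**Definition 2.1.** Let $\mathscr E$ be the set of entire functions $F$ with $|F(t)|\le Ce^{C|t|^2}$ for some $C$. The link is *admissible* if $F_0g=F_1$ on $\mathbb R$ for some $F_0,F_1\in\mathscr E$ with $F_0\not\equiv0$.

For an admissible link, Lemma 4.1 provides an entire weight $\omega$, positive on $\mathbb R$, and a constant $\alpha>0$ such that

$$\psi(t,y):=\omega(t)\{g(t)-y\}\ \text{ is entire in }t,\qquad|\psi(t,y)|\le Ce^{\alpha(\operatorname{Im}t)^2}.\tag{2.1}$$

One can take $\omega(t)=e^{-t^2}\cosh(t/2)$ for the logistic link and $\omega=1$ for the probit link. Given a pilot estimate $\tilde\theta$ and a step size $\eta>0$, put

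$$\Phi(Z,v):=v-\eta X\psi\big(X^\top(\tilde\theta+v),Y\big).\tag{2.2}$$

The pilot error $\theta-\tilde\theta$ is a fixed point of the mean of this map.

Take $q$ disjoint folds of $m$ observations, and let $\Phi_a$ be the average of $\Phi(Z_i,\cdot)$ over fold $a$. With $E$ from (1.2), define

$$N_a:=I_2^{\otimes(a-1)}\otimes E\otimes I_2^{\otimes(q-a)},\qquad N_S:=\prod_{a\in S}N_a\quad(S\subseteq\{1,\dots,q\}).$$

The $N_a$ commute, $N_a^2=0$, and the $N_S$ are linearly independent. The *asymmetrized equation* is

$$\mathbf v=\sum_{a=1}^qN_a\Phi_a(\mathbf v),\qquad\mathbf v=\sum_{S\ne\emptyset}v_SN_S,\quad v_S\in\mathbb R^d.\tag{2.3}$$

The entries of $\mathbf v$ are commuting nilpotent matrices, and $\Phi_a(\mathbf v)$ is defined by its Taylor series at zero, which terminates. The coefficient of $N_S$ on the right involves only $v_T$ with $T\subsetneq S$. Hence the solution is unique, and $q$ iterations from zero reach it. We remove the dilution by setting

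$$\hat v:=\sum_{S\ne\emptyset}\frac{v_S}{(q)_{|S|}}.\tag{2.4}$$

**Algorithm 1 (Coefficient inference by random splitting).**

*Input:* the sample, a unit vector $u$, the constants $K,\eta$, and integers $q$ and $R\ge2$.

1. Draw at random $R$ groups of $q$ folds, all disjoint and of size $m=\lfloor n/(2Rq)\rfloor$.
2. On the remaining observations, let $\tilde\theta$ minimize the convex function $\sum_i\int_0^{X_i^\top\vartheta}\{g(t)-Y_i\}\,dt$ over $|\vartheta|\le K$.
3. For each group $i$, compute $\hat v^{(i)}$ from (2.3)–(2.4) and set $\hat\theta^{(i)}=\tilde\theta+\hat v^{(i)}$.
4. Return the mean $\hat\theta$ of the $\hat\theta^{(i)}$ and the sample standard deviation $\hat s$ of the $u^\top\hat\theta^{(i)}$.

**Remark 2.2.** A product in the span of the $N_S$ costs $O(3^q)$ operations. Given the derivatives of $\psi$ up to order $q$ at the pilot fitted values, solving (2.3) takes $O(nq(d2^q+q3^q))$ arithmetic operations. This is polynomial in $n$ when $q=O(\log n)$. The groups serve only for studentization, as in Ibragimov and Müller (2010).

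**Theorem 2.3 (Validity of Algorithm 1).** *Suppose that Assumption A holds and that $g$ is admissible. Fix $R\ge2$. There are $\kappa,\eta,A>0$, depending only on $(g,\omega,K,R)$, with the following property. If $d\le\kappa n$ and $q=\lceil A\log n\rceil$, then for some deterministic $\sigma_n\asymp1$,*

$$\frac{\sqrt n\,u^\top(\hat\theta-\theta)}{\sigma_n}\Rightarrow N(0,1),\qquad\frac{\sqrt R\,u^\top(\hat\theta-\theta)}{\hat s}\Rightarrow t_{R-1},\qquad\hat s=O_{\mathbb P}(n^{-1/2}).$$

The Student interval thus has asymptotically exact coverage and length of order $n^{-1/2}$. The theorem rests on a general statement about random holomorphic maps.

**Proposition 2.4 (Fixed points by random splitting).** *Fix $r,L>0$ and $\lambda\in(0,1)$. Let $\Phi(Z,\cdot):\mathbb C^d\to\mathbb C^d$ be a random entire map that preserves $\mathbb R^d$, with $\mathbb E\sup_{|v|\le2r}|\Phi(Z,v)|^2<\infty$ and mean $\bar\Phi$. Suppose that*

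$$\sup_{|v|\le r}|\bar\Phi(v)|\le(1-\lambda)r,\qquad\sup_{|v|\le2r,\ |w|\le1}\|w^\top\Phi(Z,v)\|_4\le L.\tag{2.5}$$

*Then $\bar\Phi$ has a unique fixed point $v^*$ with $|v^*|<r$, and $J:=I-\nabla\bar\Phi(v^*)$ is invertible.*

*Moreover, there is $\kappa_0=\kappa_0(r,L,\lambda)>0$ such that the following holds when $n=qm\to\infty$, $q\ge(2/\lambda)\log n$ and $d+q\le\kappa_0n$. For each real unit vector $u$, we have $\mathbb E|u^\top(\hat v-v^*)|^2\le C/n$. There is a number $\sigma$ with*

$$\operatorname{Var}\big(u^\top J^{-1}\Phi(Z,v^*)\big)\le\sigma^2\le C\tag{2.6}$$

*such that $\sqrt n\,u^\top(\hat v-v^*)/\sigma\Rightarrow N(0,1)$, provided $\sigma$ stays away from zero.*

### 2.2 Links That Are Not Admissible

The Cauchy link is not admissible. Its derivative has simple poles at $\pm\mathrm i$, so it is not the derivative of a meromorphic function.

The complementary log-log link $g(t)=1-\exp(-e^t)$ is not admissible either. The function $F_1=F_0g$ would vanish at $\log(2\pi k)+\mathrm i\pi/2$ for every integer $k\ge1$. By Jensen's formula, a nonzero member of $\mathscr E$ has only $O(T^2)$ zeros in $|t|\le T$.

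**Theorem 2.5 (Necessity).** *Suppose that $g$ satisfies (A1) and is not admissible. Let $K\ge3$, $\kappa>0$ and $d\ge\kappa n$. Then, for every $M>0$,*

$$\liminf_{n\to\infty}\ \inf_{\hat t}\ \sup_{P\in\mathcal P_d(g,K)}P^{\otimes n}\big(\sqrt n\,|\hat t-\theta_1|\ge M\big)\ge\frac12,$$

*where the infimum is over all estimators.*

The designs in the proof are simple. They consist of standard Gaussian covariates and one random sign, whose conditional mean given the others is $O(n^{-1/2})$.

## 3 Average Treatment Effect

Now $Y$ is a treatment indicator, and we also observe an outcome $O$, so that $Z=(X,Y,O)$.

**Assumption B.** The pair $(X,Y)$ satisfies Assumption A with the logistic link. Also $\mathbb E|O|^5\le K^5$ and $\operatorname{Var}(O\mid X,Y)\ge K^{-2}$.

The target is $\tau:=\mathbb E\,\mu(Z,\theta)$, where

$$\mu(Z,\vartheta):=YO\big(1+e^{-X^\top\vartheta}\big)-(1-Y)O\big(1+e^{X^\top\vartheta}\big).$$

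This is the inverse propensity formula, and it equals the average treatment effect under unconfoundedness. The regression of $O$ on $(X,Y)$ need not have any particular form.

**Algorithm 2 (Treatment effect inference).**

1. Run Algorithm 1, and let $\mu_a$ be the average of $\mu(Z_i,\cdot)$ over fold $a$.
2. In group $i$, expand $\sum_aN_a\mu_a(\tilde\theta+\mathbf v)=\sum_{S\neq\emptyset}\tau_SN_S$ and set $\hat\tau^{(i)}=\sum_{S\neq\emptyset}\tau_S/(q)_{|S|}$.
3. Return the mean $\hat\tau$ and the sample standard deviation $\hat s$ of the $\hat\tau^{(i)}$.

**Theorem 3.1 (Validity of Algorithm 2).** *Under Assumption B, the conclusions of Theorem 2.3 hold with $\hat\tau-\tau$ in place of $u^\top(\hat\theta-\theta)$.*

## 4 Proof Strategy and Proofs of the Main Results

### 4.1 Auxiliary Lemmas

The first two lemmas reduce the regression problem to Proposition 2.4.

**Lemma 4.1 (Entire score).** *Every admissible link has an entire weight $\omega$, positive on $\mathbb R$, for which (2.1) holds.*

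**Lemma 4.2 (Pilot estimate).** *Suppose that Assumption A holds and that $g$ is admissible. There are constants $\eta,r,\lambda,L,\kappa_1>0$ such that the following holds with probability tending to one when $d\le\kappa_1n$. Given the pilot, the map (2.2) satisfies the hypotheses on $\Phi$ in Proposition 2.4. Its fixed point is $v^*=\theta-\tilde\theta$, and the left side of (2.6) is at least $c$.*

For the next three lemmas we work under the hypotheses of Proposition 2.4. Let $\mathbb B$ be the Banach space of continuous maps $\{|v|\le r\}\to\mathbb C^d$ that are holomorphic in the interior, with the supremum norm $\|\cdot\|$. Put

$$\zeta_a:=\sqrt m\,(\Phi_a-\bar\Phi),\qquad\zeta_S:=(\zeta_a)_{a\in S},\qquad\rho:=\lambda r/2.$$

**Lemma 4.3 (Fixed-point series).** *Each $F\in\mathbb B$ with $\|F\|<r$ has a unique fixed point $\mathsf v(F)$, which is holomorphic in $F$. There are continuous symmetric multilinear maps $L_k$ such that*

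$$\mathsf v(F)=\sum_{k\ge1}L_k(F,\dots,F),\qquad|L_k(F,\dots,F)|\le r(\|F\|/r)^k.$$

*Moreover, $\|J^{-1}\|\le1/\lambda$, and the solution of (2.3) is $v_S=|S|!\,L_{|S|}(\Phi_a:a\in S)$.*

The next estimate is what allows proportional dimension. It gains a factor $j!$ over a term-by-term bound, and it does not involve the size of $\mathbb E\|\zeta_1\|^2$.

**Lemma 4.4 (Gaussian comparison).** *Let $f$ be a holomorphic function on $\{\|F-\bar\Phi\|<\rho\}$ with $|f|\le1$. Then, for all $j\ge1$,*

$$\frac1{j!}\,\mathbb E\big|D^jf(\bar\Phi)[\zeta_1,\dots,\zeta_j]\big|^2\le C^j(d+j)^{j-1}.$$

Define the kernels

$$f_j(\zeta_1,\dots,\zeta_j):=n^{-(j-1)/2}\,u^\top D^j\mathsf v(\bar\Phi)[\zeta_1,\dots,\zeta_j].$$

They are real, symmetric, and centered in each argument. For $1\le i<j$, let $\|f_j\|_{(i)}$ be the norm of $f_j$ as an integral operator between the $L^2$ spaces of $i$ and $j-i$ arguments.

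**Lemma 4.5 (Kernel bounds).** *For fixed $j$ and $d\le n$, we have $\|f_j\|_4\le C_j$, and $\|f_j\|_{(i)}\le C_jn^{-1/4}$ for $1\le i<j$.*

We use the following variant of the central limit theorem of de Jong (1990).

**Lemma 4.6 (Normal limit).** *Fix $k$, and let $\zeta_1,\dots,\zeta_q$ be i.i.d., with $q\to\infty$. For $j\le k$, let $f_j$ be real symmetric kernels that are centered in each argument. Suppose that $\|f_j\|_4=O(1)$, $\|f_j\|_2^2\to s_j$, and $\|f_j\|_{(i)}\to0$ for $1\le i<j$. Then*

$$\sum_{j\le k}q^{-j/2}\sum_{|S|=j}f_j(\zeta_S)\Rightarrow N\Big(0,\sum_{j\le k}s_j/j!\Big).$$

The last two lemmas serve the lower bound. Let $G\sim N(0,1)$ and $\mathbb P(Y=y\mid G)=g_y(G)$. The score $\ell(t,y):=g_y'(t)/g_y(t)$ lies in $L^2(G,Y)$ by (A1). For $\nu\in(0,1]$, write $G=\sqrt{1-\nu}\,G_0+\sqrt\nu\,G_1$ with independent standard Gaussians, where $Y$ depends on them only through $G$. Put

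$$T_\nu s:=\mathbb E[s(G,Y)\mid G_0,Y].$$

The norm $\|T_\nu s\|_2$ is nonincreasing in $\nu$. To see this, realize $G$ as a Brownian motion at time one, and condition on $Y$ and on the path up to time $1-\nu$.

**Lemma 4.7 (Zero information).** *If $g$ is not admissible and $\nu\in(0,1)$, then $\inf_f\|T_\nu(\ell+f)\|_2=0$, where $f$ ranges over bounded continuous functions of $G$ alone.*

Let $\kappa\le1$, and let $C_g\ge0$ be an upper bound for both $(\log g_y)''$. Set

$$p:=\lceil\kappa n/2\rceil,\qquad\delta:=\frac{\kappa}{2+18C_g},\qquad\nu_0:=\frac{\delta}{2e}\,8^{-4/\kappa}.$$

Draw $b\sim N(\sqrt{1-\delta}\,e_1,\delta I_p/p)$. Given $b$, draw i.i.d. pairs with $V_i\sim N(0,I_p)$ and $\mathbb P(Y_i=1\mid V_i,b)=g(V_i^\top b)$. Let $\mathbf V$ be the matrix with rows $V_i^\top$, and let $\langle\cdot\rangle$ denote posterior expectation given $(V_i,Y_i)_{i\le n}$.

**Lemma 4.8 (Posterior estimates).** *With probability tending to one, $\|\mathbf V\|\le3\sqrt n$, and the posterior variance of every smooth $F(b)$ is at most $n^{-1}\langle|\nabla F|^2\rangle$. For every bounded Lipschitz $s$,*

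$$\limsup_{n\to\infty}\mathbb E\big\langle s(V_n^\top b,Y_n)\big\rangle^2\le\|T_{\nu_0}s\|_2^2.$$

### 4.2 Proof of Proposition 2.4

Lemma 4.3 gives the claims about $v^*$ and $J$. It also gives

$$\hat v=\sum_{k=1}^q\binom qk^{-1}\sum_{|S|=k}L_k(\Phi_a:a\in S).$$

Let $\mathsf v_q(F)=\sum_{k\le q}L_k(F,\dots,F)$. Substitute $\Phi_a=\bar\Phi+m^{-1/2}\zeta_a$ and use $\binom{q-j}{k-j}/\binom qk=\binom kj/\binom qj$. This yields the exact identity

$$\hat v=\mathsf v_q(\bar\Phi)+\sum_{j=1}^q\frac{m^{-j/2}}{(q)_j}\sum_{|S|=j}D^j\mathsf v_q(\bar\Phi)[\zeta_S].\tag{4.1}$$

No fold occurs twice in any term. The random terms are therefore centered and mutually orthogonal.

Let $c_j:=q^j/(q)_j\le e^j$. Consider the $j$-th layer of (4.1) with $\mathsf v_q$ replaced by a function $f$ as in Lemma 4.4. Its second moment is

$$\frac{c_j}{n^jj!}\,\mathbb E\big|D^jf(\bar\Phi)[\zeta_1,\dots,\zeta_j]\big|^2\le\frac{(eC)^j}n\Big(\frac{d+q}n\Big)^{j-1}\le\frac{C'2^{-j}}n,\tag{4.2}$$

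provided $\kappa_0$ is small.

On $\{\|F-\bar\Phi\|<\rho\}$, we have $|\mathsf v|\le r$ and $|\mathsf v-\mathsf v_q|\le C(1-\lambda/2)^q\le C/n$. Apply (4.2) to $u^\top\mathsf v$ and to $u^\top(\mathsf v-\mathsf v_q)$, after normalization. We obtain

$$\sqrt n\,u^\top(\hat v-v^*)=\sum_{j=1}^qc_jq^{-j/2}\sum_{|S|=j}f_j(\zeta_S)+\mathrm{Rem},\qquad\|\mathrm{Rem}\|_2\le Cn^{-1/2},$$

where the $j$-th summand has second moment at most $C2^{-j}$. This proves the mean square bound.

Set

$$\sigma^2:=\sum_{j=1}^q\|f_j\|_2^2/j!.\tag{4.3}$$

The $j$-th term is at most $C2^{-j}$. The first term is the left side of (2.6), because $D\mathsf v(\bar\Phi)[\zeta]=J^{-1}\zeta(v^*)$.

From any subsequence, extract a further one along which every $\|f_j\|_2$ converges. For fixed $k$, we have $c_j\to1$ for $j\le k$, and Lemmas 4.5 and 4.6 give the normal limit of the first $k$ layers. The other layers have total second moment at most $C2^{-k}$. Letting $k\to\infty$ completes the proof. ∎

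### 4.3 Proofs of Theorems 2.3 and 3.1

Take the constants of Lemma 4.2 and put $A=4/\lambda$. Each group has $qm\ge n/(3R)$ observations for large $n$. For small $\kappa$, we therefore have $d\le\kappa_1n$ and $d+1+q\le\kappa_0qm$.

Condition on a pilot for which Lemma 4.2 holds. The $R$ estimates are then i.i.d., and Proposition 2.4 applies to each. The maps $w\mapsto\bar\Phi(v^*+w)-v^*$ and $w\mapsto\zeta_a(v^*+w)$ do not involve $\tilde\theta$. Hence neither do the kernels $f_j$ or the number $\sigma$ in (4.3).

It follows that the variables $\sqrt{qm}\,u^\top(\hat\theta^{(i)}-\theta)/\sigma$ converge jointly to independent standard Gaussians. This holds along every sequence of such pilots, and so it holds unconditionally. Since $\sigma\asymp1$, the continuous mapping theorem proves Theorem 2.3.

For Theorem 3.1, consider on $\mathbb C^{d+1}$ the map

$$\Phi^+(Z,(v,t)):=\big(\Phi(Z,v),\ \varepsilon\mu(Z,\tilde\theta+v)\big).$$

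Hölder's inequality and (A2) give $\|\mu(Z,\tilde\theta+v)\|_4\le C$ for $|v|\le2r$. The envelope $|O|(1+e^{C|X|})$ is square integrable. Thus, for a small constant $\varepsilon$, (2.5) holds with $\lambda/2$ in place of $\lambda$. The fixed point is $(\theta-\tilde\theta,\varepsilon\tau)$, and the last coordinate of (2.4) is $\varepsilon\hat\tau^{(i)}$.

For this coordinate, the variable on the left of (2.6) is $\varepsilon\mu(Z,\theta)$ plus a function of $(X,Y)$. Its variance is at least $\varepsilon^2K^{-2}$, because the coefficient of $O$ in $\mu$ has modulus at least one. The preceding argument now applies unchanged. ∎

### 4.4 Proof of Theorem 2.5

We may assume $\kappa\le1$, and we use the prior of Lemma 4.8. The covariate is $X=(W,V)$, with $W\in\{-1,1\}$ and $V\sim N(0,I_p)$. The other $d-p-1$ coordinates are independent standard Gaussians with coefficient zero, and we omit them.

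Fix $\varepsilon>0$ and put $\beta=2M/\sqrt n$. By Lemma 4.7, there is a bounded continuous $f$ with $\|T_{\nu_0}(\ell+f)\|_2\le\varepsilon$. Choose $s(t,y)$, smooth and compactly supported in $t$, with $\|s-\ell-f\|_2\le\varepsilon$. Then $\|T_{\nu_0}s\|_2\le2\varepsilon$.

Writing $t=V^\top b$, define three laws by the conditional probability of $(W,Y)=(w,y)$ given $V$:

$$\begin{aligned}P_b^0&:\quad\tfrac12\,g_y(t),\\P_b^1&:\quad\tfrac12\{1+\beta wf(t)\}\,g_y(t+\beta w),\\\tilde P_b&:\quad\tfrac12\{1+\beta ws(t,y)\}\,g_y(t).\end{aligned}$$

The first two satisfy (1.1), with $\theta=(0,b)$ and $\theta=(\beta,b)$ respectively. With prior probability tending to one, $\big||b|-1\big|\le n^{-1/4}$. On this event both belong to $\mathcal P_d(g,K)$ for large $n$. Indeed, the sub-Gaussian norm of $u^\top X$ is at most $(\log2)^{-1/2}+(8/3)^{1/2}<3$, and $\mathbb EXX^\top=I+O(\beta)$ in operator norm.

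Let $\mathbf P^0,\mathbf P^1,\tilde{\mathbf P}$ be the mixtures over $b$ of the $n$-fold products. We compare the first two through the third.

*Comparison of $\mathbf P^1$ and $\tilde{\mathbf P}$.* Write $\mathsf H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. The functions $\sqrt{g_y}$ are Lipschitz by (A1). Bounded convergence therefore gives

$$\beta^{-2}\,\mathsf H^2(P_b^1,\tilde P_b)\to\tfrac14\|\ell+f-s\|_2^2,$$

uniformly over $\big||b|-1\big|\le n^{-1/4}$. Since $\mathrm{TV}\le\mathsf H$ and $\mathsf H^2$ is subadditive over products, $\mathrm{TV}(\mathbf P^1,\tilde{\mathbf P})\le M\varepsilon+o(1)$.

*Comparison of $\tilde{\mathbf P}$ and $\mathbf P^0$.* The joint law of $b$ and $(V_i,Y_i)_{i\le n}$ is the same under both. Condition on $(V_i,Y_i)_{i\le n}$, and put $s_i(b)=s(V_i^\top b,Y_i)$. Under $\mathbf P^0$ the signs are uniform. Under $\tilde{\mathbf P}$ they have relative density $\langle\prod_i(1+\beta W_is_i(b))\rangle$. With two independent posterior draws $b,b'$, the conditional $\chi^2$ divergence satisfies

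$$1+\chi^2=\Big\langle\prod_i\big(1+\beta^2s_i(b)s_i(b')\big)\Big\rangle\le\big\langle e^{4M^2Q}\big\rangle,\qquad Q:=\frac1n\sum_is_i(b)s_i(b').$$

On the event of Lemma 4.8, $Q$ and its gradient are bounded, so its posterior variance is $O(1/n)$. Hence $1+\chi^2\le e^{4M^2\langle Q\rangle}+o(1)$, where $\langle Q\rangle=n^{-1}\sum_i\langle s_i\rangle^2$.

We have $\mathrm{TV}\le\min\{1,\frac12\sqrt{\chi^2}\}$, and $\min\{1,\frac12\sqrt{e^x-1}\}\le\sqrt x$ for $x\ge0$. Averaging, and using exchangeability and Lemma 4.8, we get

$$\mathrm{TV}(\tilde{\mathbf P},\mathbf P^0)\le2M\big(\mathbb E\langle s_n\rangle^2\big)^{1/2}+o(1)\le4M\varepsilon+o(1).$$

Consequently, every estimator satisfies

$$\mathbf P^0\big(|\hat t|\ge\beta/2\big)+\mathbf P^1\big(|\hat t-\beta|\ge\beta/2\big)\ge1-5M\varepsilon-o(1).$$

Since $\beta/2=M/\sqrt n$ and $\varepsilon$ is arbitrary, the theorem follows. ∎

## Appendix A. Proofs of Lemmas

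### A.1 Proof of Lemma 4.1

Let $F_0g=F_1$, with $|F_0|,|F_1|\le Ce^{\alpha_0|t|^2}$. List the real zeros of $F_0$ as $x_1,x_2,\dots$, with multiplicities $m_k$. Since $|F_1|\le|F_0|$ on $\mathbb R$, the functions $F_{i,k}=F_i/(t-x_k)^{m_k}$ are entire for $i=0,1$. Put also $F_{i,0}=F_i$. Each satisfies $|F_{i,k}|\le C_ke^{\alpha_0|t|^2}$, with the same $\alpha_0$. Define

$$\omega_i(t):=e^{-2\alpha_0t^2}\sum_{k\ge0}2^{-k}C_k^{-2}F_{i,k}(t)\,\overline{F_{0,k}(\bar t)}.$$

These functions are entire and bounded by $2e^{4\alpha_0(\operatorname{Im}t)^2}$. On $\mathbb R$, we have $\omega_0>0$ and $\omega_1=\omega_0g$. Take $\omega=\omega_0$. ∎

### A.2 Proof of Lemma 4.2

We first note a consequence of (A2). By Cauchy–Schwarz, there is $T=T(K)$ such that $\mathbb E[(u^\top X)^2\mathbf 1\{|X^\top\vartheta|>T\}]\le1/(2K^2)$ whenever $|u|=1$ and $|\vartheta|\le K$. Hence, for each bounded, continuous and positive function $h$,

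$$c_hI\preceq\mathbb E[h(X^\top\vartheta)XX^\top]\preceq C_hI\qquad(|\vartheta|\le K).\tag{A.1}$$

Let $r_0=1/(4K\sqrt\alpha)$ and $\Psi(Z,\vartheta)=X\psi(X^\top\vartheta,Y)$. Take $\vartheta$ real, and $v,w$ complex with $|v|\le r_0$ and $|w|\le1$. Then (2.1), (A2) and Cauchy–Schwarz give

$$\mathbb E|w^\top\Psi(Z,\vartheta+v)|^4\le C\,\mathbb E\big[|w^\top X|^4e^{4\alpha(X^\top\operatorname{Im}v)^2}\big]\le C.\tag{A.2}$$

The squared envelope is at most $C|X|^2e^{2\alpha r_0^2|X|^2}$. It is integrable, because $|X|\le2\max_u|u^\top X|$ over a finite net of the sphere.

Let $\bar\Psi=\mathbb E\Psi$. By (1.1), $\bar\Psi(\theta)=0$ and $H:=\nabla\bar\Psi(\theta)=\mathbb E[(\omega g')(X^\top\theta)XX^\top]$. By (A.1), we can fix $\eta,\lambda$ with $3\lambda I\preceq\eta H\preceq I$. Cauchy's estimate and (A.2) give $|\bar\Psi(\theta+w)-Hw|\le C|w|^2$ for complex $|w|\le r_0/2$. Thus, if $r\le r_0/4$, $|\tilde\theta-\theta|\le\lambda r$ and $|v|\le r$, then

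$$|\bar\Phi(v)|\le(1-3\lambda)r+\lambda r+Cr^2.$$

This is at most $(1-\lambda)r$ for a small constant $r$, so (2.5) holds. The fixed point is $\theta-\tilde\theta$, and $J=\eta H$. The left side of (2.6) equals

$$u^\top H^{-1}\,\mathbb E[(\omega^2g_0g_1)(X^\top\theta)XX^\top]\,H^{-1}u,$$

which is at least $c$ by (A.1).

It remains to bound the pilot error. The loss in Algorithm 1 is 1-Lipschitz in $X^\top\vartheta$ and vanishes at $\vartheta=0$. Its centered empirical average therefore has sub-Gaussian increments of size $C|\vartheta-\vartheta'|/\sqrt n$. By Dudley's tail bound (Vershynin, 2018, Section 8.1), its absolute value is at most $C\sqrt{\kappa_1}$ throughout $|\vartheta|\le K$, with probability at least $1-2e^{-\kappa_1n}$.

The population loss is minimized at $\theta$, and it is strongly convex on this ball by (A.1). Hence $|\tilde\theta-\theta|^2\le C\sqrt{\kappa_1}\le(\lambda r)^2$ for small $\kappa_1$. ∎

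### A.3 Proof of Lemma 4.3

We use the theorem of Earle and Hamilton (1970): if a holomorphic self-map of a bounded domain has its image at positive distance from the boundary, then it has a unique fixed point, and its iterates converge to that point.

This applies when $\|F\|<r$. The iterates $F^{\circ k}(0)$ are holomorphic in $F$ and bounded by $r$. By Vitali's theorem on complex lines, their limit $\mathsf v(F)$ is holomorphic. Cauchy's estimate for $t\mapsto\mathsf v(tF)$ gives the bound on $L_k$.

Regard $w\in\mathbb C^d$ as a constant map. Differentiating the fixed-point equation gives $J\,D\mathsf v(\bar\Phi)[w]=w$, and Cauchy's estimate gives $|D\mathsf v(\bar\Phi)[w]|\le|w|/\lambda$. This bounds $J^{-1}$.

Finally, for small $t\in\mathbb C^q$, the power series $v(t)=\mathsf v(\sum_at_a\Phi_a)$ solves $v=\sum_at_a\Phi_a(v)$. Substituting $N_a$ for $t_a$ gives the solution of (2.3). The coefficient of $\prod_{a\in S}t_a$ in $v(t)$ is $|S|!\,L_{|S|}(\Phi_a:a\in S)$. ∎

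### A.4 Proof of Lemma 4.4

By (2.5) and the formula for the fourth moment of an independent sum,

$$\|w^\top\zeta_1(v)\|_4\le C\qquad(|v|\le2r,\ |w|\le1).\tag{A.3}$$

Let $(e_l)$ be a real orthonormal basis of the square integrable functions of $\zeta_1$, and put $h_l=\mathbb E[e_l\zeta_1]\in\mathbb B$. For $x\in\mathbb C^N$, Cauchy–Schwarz and (A.3) give

$$\sup_{|v|\le2r}\Big|\sum_{l\le N}x_lh_l(v)\Big|\le C|x|.\tag{A.4}$$

By Cauchy's estimate, the vector $(w^\top h_l(v))_{l\le N}$ is then a $C$-Lipschitz function of $(w,v)$ on $\{|w|\le1,\ |v|\le r\}$.

Let $\gamma_l$ be independent standard complex Gaussians, and let $\mathbb G=\sum_{l\le N}\gamma_lh_l$. The norm $\|\mathbb G\|$ is the supremum of the Gaussian process $\operatorname{Re}w^\top\mathbb G(v)$ over a bounded subset of $\mathbb R^{4d}$. Dudley's bound gives, uniformly in $N$,

$$\big(\mathbb E\|\mathbb G\|^k\big)^{1/k}\le C\sqrt{d+k}\qquad(k\ge1).\tag{A.5}$$

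Put $\mathsf M=D^jf(\bar\Phi)/j!$ and $\mathsf p(h)=\mathsf M(h,\dots,h)$. Parseval's identity gives

$$\mathbb E|\mathsf M(\zeta_1,\dots,\zeta_j)|^2=\sum_{l_1,\dots,l_j}|\mathsf M(h_{l_1},\dots,h_{l_j})|^2.$$

The monomials $\prod_l\gamma_l^{k_l}$ are orthogonal, with squared norms $\prod_lk_l!$. Therefore

$$j!\sum_{l_1,\dots,l_j\le N}|\mathsf M(h_{l_1},\dots,h_{l_j})|^2=\mathbb E|\mathsf p(\mathbb G)|^2=\frac1j\,\mathbb E\sum_{l\le N}\big|D\mathsf p(\mathbb G)[h_l]\big|^2.\tag{A.6}$$

Cauchy's estimates give $|\mathsf p(h)|\le(\|h\|/\rho)^j$, and then $\|D\mathsf p(h)\|\le(2/\rho)^j\|h\|^{j-1}$. By duality and (A.4), the last sum in (A.6) is at most $C\|D\mathsf p(\mathbb G)\|^2$. By (A.5), the quantity (A.6) is thus at most $C^j(d+j)^{j-1}$. As $N$ increases, its left side converges to the left side of the lemma. ∎

### A.5 Proof of Lemma 4.5

*Fourth moments.* Let $U_S=D^{|S|}\mathsf v(\bar\Phi)[\zeta_S]$. Differentiate the fixed-point equation of $\bar\Phi+\sum_at_a\zeta_a$ once in each $t_a$, $a\in S$. This gives

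$$JU_S=\sum_{\substack{\pi\in\Pi(S)\\|\pi|\ge2}}\nabla^{|\pi|}\bar\Phi(v^*)[U_B:B\in\pi]+\sum_{a\in S}\ \sum_{\pi\in\Pi(S\setminus a)}\nabla^{|\pi|}\zeta_a(v^*)[U_B:B\in\pi].$$

Here $\Pi$ denotes set partitions, and the empty partition contributes $\zeta_a(v^*)$. Cauchy's formula on a polydisc and (A.3) give $\|w^\top\nabla^k\zeta_a(v^*)[w_1,\dots,w_k]\|_4\le C_k$ for unit vectors. By (2.5), the same bound holds for $\bar\Phi$.

We show by induction that $\|w^\top U_S\|_4\le C_{|S|}d^{(|S|-1)/2}$ for unit $w$. Summing over coordinates, this bound implies $\big\||U_S|\big\|_4\le C_{|S|}d^{|S|/2}$. In each term above, the factors depend on disjoint sets of folds and are independent.

- In the first sum, condition on all blocks but one. Use the directional bound for that block and the norm bound for the others.
- In the second sum, condition on all folds except $a$. Use the derivative bound for $\zeta_a$ and the norm bound for every block.

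Both cases give $C_{|S|}d^{(|S|-1)/2}$. Since $\|J^{-1}\|\le1/\lambda$, the induction closes, and $\|f_j\|_4\le C_j$.

*Operator norms.* This step follows the idea of second-order Poincaré inequalities (Chatterjee, 2009). The multilinear form $\mathsf M=u^\top D^j\mathsf v(\bar\Phi)$ has norm at most $C_j$. Let $\mathsf A$ be the matrix with entries $\mathsf M(h_{l_1},\dots,h_{l_j})$, where all $l_s\le N$, the rows are indexed by $(l_1,\dots,l_i)$, and the columns by the remaining indices.

Take independent copies $\mathbb G_s$ of $\mathbb G$, with coefficient vectors $\gamma^s$, and put

$$\Lambda^2:=\big|(\gamma^1\otimes\cdots\otimes\gamma^i)^\top\mathsf A\big|^2=\mathbb E\big[|\mathsf M(\mathbb G_1,\dots,\mathbb G_j)|^2\ \big|\ \mathbb G_1,\dots,\mathbb G_i\big].$$

Use (A.4) in the last argument and (A.5) in the other integrated arguments. For the gradient, use (A.4) in argument $s$ as well. We get

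$$\Lambda\le C_jd^{(j-i-1)/2}\prod_{s\le i}\|\mathbb G_s\|,\qquad|\nabla_{\gamma^s}\Lambda|\le C_jd^{(j-i-1)/2}\prod_{s'\le i,\ s'\ne s}\|\mathbb G_{s'}\|.$$

The Gaussian Poincaré inequality and (A.5) yield $\operatorname{Var}(\Lambda^2)\le C_jd^{2j-3}$.

On the other hand, the products $\prod_{s\le i}(\gamma^s_{l_s}\overline{\gamma^s_{l'_s}}-\mathbf 1\{l_s=l_s'\})$ are centered and orthonormal. The coefficients of $\Lambda^2$ on them are the entries of $\mathsf A\mathsf A^*$. Hence

$$\|\mathsf A\|^4\le\|\mathsf A\mathsf A^*\|_{\mathrm F}^2\le\operatorname{Var}(\Lambda^2)\le C_jd^{2j-3}.$$

Letting $N$ increase gives $\|f_j\|_{(i)}^4\le C_jd^{2j-3}/n^{2j-2}\le C_j/n$. ∎

### A.6 Proof of Lemma 4.6

Let $\Delta_a$ collect the terms with $\max S=a$. These are martingale differences. In $\mathbb E\Delta_a^4$, a product of four kernels has mean zero unless every index occurs at least twice. Counting the remaining products gives $\mathbb E\Delta_a^4=O(q^{-2})$, so Lyapunov's condition holds.

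The sum of the conditional variances is

$$\Gamma=\sum_{j,j'\le k}q^{-(j+j')/2}\sum_{|I|=j-1,\ |I'|=j'-1}\big(q-\max(I\cup I')\big)\,\xi_{I,I'},$$

where $\max\emptyset=0$ and $\xi_{I,I'}=\mathbb E_\zeta[f_j(\zeta,\zeta_I)f_{j'}(\zeta,\zeta_{I'})]$. We have $\|\xi_{I,I'}\|_2=O(1)$. Since $\xi_{I,I'}$ is centered in each variable of $I\triangle I'$, its Hoeffding components $\xi^T_{I,I'}$ are indexed by the sets $(I\triangle I')\cup T$ with $T\subseteq I\cap I'$.

Fix $j,j'$, $o=|I\cap I'|$ and $t=|T|$. There are at most $q^{j+j'-2-2o+t}$ such sets, and each arises from $O(q^{o-t})$ triples $(I,I',T)$. Components indexed by different sets are orthogonal. Their total contribution to $\Gamma$ therefore has second moment at most

$$Cq^{2-j-j'}\,q^{j+j'-2-2o+t}\,q^{2(o-t)}\max\|\xi^T_{I,I'}\|_2^2=Cq^{-t}\max\|\xi^T_{I,I'}\|_2^2.$$

This tends to zero if $t\ge1$. If $t=0$, the component is the contraction of $f_j$ and $f_{j'}$ over $o+1$ arguments. It is constant when $j=j'=o+1$. Otherwise, say $j>o+1$, its norm is at most $\|f_j\|_{(o+1)}\|f_{j'}\|_2\to0$.

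Thus $\operatorname{Var}\Gamma\to0$, while $\mathbb E\Gamma\to\sum_js_j/j!$. The martingale central limit theorem (Hall and Heyde, 1980, Chapter 3) completes the proof. ∎

### A.7 Proof of Lemma 4.7

It suffices to show that the functions $T_\nu f$ are dense in $L^2(G_0,Y)$. Let $h\in L^2(G_0,Y)$ be orthogonal to all of them. Then $\mathbb E[h(G_0,Y)\mid G]=0$.

Given $G=t$, the variable $G_0$ is $N(\sqrt{1-\nu}\,t,\nu)$ and independent of $Y$. Let $\varphi_\nu$ be the $N(0,\nu)$ density. The joint density of $(G_0,Y)$ at $(x,y)$ is at least

$$c\int_{-1}^1\varphi_\nu(x-\sqrt{1-\nu}\,t)\,dt\ge c'\varphi_\nu(x).$$

Hence $h(\cdot,y)\in L^2(\varphi_\nu)$. By Cauchy–Schwarz, the functions

$$H_y(t):=e^{-(1-\nu)t^2/(2\nu)}\int h(x,y)\,e^{\sqrt{1-\nu}\,tx/\nu}\varphi_\nu(x)\,dx$$

belong to $\mathscr E$. For real $t$, we have $H_y(t)=\mathbb E[h(G_0,y)\mid G=t]$.

The orthogonality now reads $gH_1+(1-g)H_0=0$, that is, $(H_0-H_1)g=H_0$. Since $g$ is not admissible, $H_0-H_1\equiv0$, and so $H_0\equiv H_1\equiv0$. Uniqueness of the Laplace transform gives $h=0$. ∎

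### A.8 Proof of Lemma 4.8

Since $p\le n$, we have $\|\mathbf V\|\le3\sqrt n$ with probability at least $1-e^{-n/2}$. On this event, the Hessian of the negative log posterior is at least $(p/\delta-9C_gn)I\succeq nI$. The inequality of Brascamp and Lieb (1976) gives the stated variance bound.

The same argument applies to the posterior $\langle\cdot\rangle_-$ given the first $n-1$ observations. Let $\bar b$ be its mean, $\Sigma$ its covariance, and $\nu=\operatorname{Tr}\Sigma$. With probability tending to one, $\Sigma\preceq I/n$ and $\nu\le1$.

*A lower bound on $\nu$.* Given the covariates, the marginal probability of the observed responses is at least $4^{-n}$, except with probability at most $2^{-n}$. The posterior density is then at most $4^n(p/(2\pi\delta))^{p/2}$. The ball of radius $\sqrt{2\nu}$ about $\bar b$ has posterior mass at least $1/2$ and volume at most $(4\pi e\nu/p)^{p/2}$. Hence $\frac12\le4^n(2e\nu/\delta)^{p/2}$, which gives $\nu\ge\nu_0$.

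*The posterior law of $V_n^\top b$.* Since $|b|^2\to1$ in $L^1$, we have $|\bar b|^2+\nu=\langle|b|^2\rangle_-\to1$ in probability. Let $b,b'$ be independent draws from $\langle\cdot\rangle_-$. The posterior variance of $|b-\bar b|^2$ is at most $4\nu/n$, and $\Sigma\preceq I/n$ controls the cross products. Thus the Gram matrix of $(\bar b,\ b-\bar b,\ b'-\bar b)$ is

$$\operatorname{diag}(1-\nu,\nu,\nu)+o_{\mathbb P}(1).$$

For a bounded Lipschitz $F$, put $F^\nu(x)=\mathbb EF(x+\sqrt\nu\,G_1)$. The vector $V_n$ is independent of $\langle\cdot\rangle_-$, and

$$\mathbb E_{V_n}\big(\langle F(V_n^\top b)\rangle_--F^\nu(V_n^\top\bar b)\big)^2=\Big\langle\mathbb E_{V_n}\prod_{x\in\{b,b'\}}\big(F(V_n^\top x)-F^\nu(V_n^\top\bar b)\big)\Big\rangle_-.$$

The inner expectation is that of a bounded Lipschitz function of a Gaussian vector whose covariance is the Gram matrix above. It vanishes when this matrix equals $\operatorname{diag}(1-\nu,\nu,\nu)$, and it is uniformly continuous in the matrix. Therefore

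$$\langle F(V_n^\top b)\rangle_--F^\nu(V_n^\top\bar b)\to0\quad\text{in }L^2.\tag{A.7}$$

*Adding the last response.* By Bayes' formula,

$$\mathbb E\big\langle s(V_n^\top b,Y_n)\big\rangle^2=\mathbb E\sum_{y=0}^1\frac{\langle s(V_n^\top b,y)\,g_y(V_n^\top b)\rangle_-^2}{\langle g_y(V_n^\top b)\rangle_-}.$$

The map $(x,z)\mapsto x^2/z$ is Lipschitz on the cone $|x|\le\|s\|_\infty z$. Apply (A.7) to $s(\cdot,y)g_y$ and to $g_y$, and use that $V_n^\top\bar b$ is conditionally Gaussian with variance $1-\nu+o_{\mathbb P}(1)$. The right side equals $\mathbb E\|T_{\nu\wedge1}s\|_2^2+o(1)$. Since $\nu\ge\nu_0$ with probability tending to one, monotonicity in $\nu$ completes the proof. ∎
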